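\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inf}{Inf}

\title[No symmetry breaking for the Potts model on general graphs]{No symmetry breaking for the anti-ferromagnetic Potts model on general graphs, asymptotically up to the tree threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

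\begin{document}

\begin{abstract}
The $q$-state anti-ferromagnetic Potts model with parameter $w$ breaks its color symmetry on the $\Delta$-regular tree when $q<(1-w)\Delta$. We show that asymptotically no graph orders earlier. For fixed $w\in[0,1)$ and $\varepsilon>0$, large $\Delta$ and $q\geq(1+\varepsilon)(1-w)\Delta$, the influence of an arbitrary boundary condition on the color of a vertex decays exponentially on \emph{every} graph of maximum degree $\Delta$, and every Gibbs measure is invariant under permutations of the colors.

The proof rests on a sharp uniqueness criterion for the hard-core model in terms of its density. For bipartite graphs and free boundary conditions we also prove exponential decay of correlations in the entire range $q>(1-w)\Delta$, for all $q$ and $\Delta$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The anti-ferromagnetic Potts model is a random coloring of a graph in which neighbors prefer different colors. It is studied in statistical physics, combinatorics and the theory of approximate counting.

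Let $G=(V,E)$ be a finite graph, let $q\geq2$ be an integer and let $w\in[0,1]$. A \emph{boundary condition} is a map $\xi:\Lambda\to[q]:=\{1,\dots,q\}$ defined on a set $\Lambda\subseteq V$. The Potts measure $\PP^\xi_G$ gives each extension $\sigma:V\to[q]$ of $\xi$ a probability proportional to $w^{\mathrm{mon}(\sigma)}$, where $\mathrm{mon}(\sigma)$ counts the monochromatic edges not contained in $\Lambda$. For $w=0$ this is the uniform distribution on proper colorings. A \emph{Gibbs measure} on an infinite graph is a measure whose conditional distributions on finite sets are of this form.

On the infinite $\Delta$-regular tree, uniqueness of the Gibbs measure is equivalent to
\begin{equation}\label{eq:criterion}
\lim_{r\to\infty}\ \max_{\xi}\ \max_{i\in[q]}\Big|\PP^\xi[\sigma_v=i]-\frac1q\Big|=0,
\end{equation}
where $\xi$ ranges over boundary conditions at distance $r$ from the vertex $v$; see \cite[Lemma~1.3]{BBR}. This property fails for $w<1-q/\Delta$ \cite{PLM}. The matching positive result was proved by Jonasson \cite{Jon} for $w=0$, by Galanis, Goldberg and Yang \cite{GGY} for $q=3$, by de Boer, Buys and Regts \cite{BBR} for $q=4$ and $\Delta\geq5$, and by Bencs and the same authors \cite{BBBR} for large $\Delta$. Wu, Xu and Yang \cite{WXY} recently settled all cases.

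Much of the interest in this threshold comes from the belief that the tree is the worst graph of maximum degree $\Delta$; see for instance \cite{Sok} for the probabilistic side and \cite{GSV} for the computational side. What is known for general graphs is far from this. Dobrushin's condition gives uniqueness for $q>2\Delta$ \cite{SS}. For proper colorings and large $\Delta$, couplings control the influence of a boundary for $q\geq1.809\Delta$ \cite{CV,CFGZZ}, and for $q\geq1.764\Delta$ in the absence of triangles \cite{GMP}. Results near the tree threshold assume that there are no short cycles \cite{CLMM,CL}. Very recently Yang \cite{Yang} proved that the Glauber dynamics for colorings has an optimal spectral gap on all graphs when $q\geq(1+1/e+\varepsilon)\Delta$. On graphs of exponential growth, however, a spectral gap does not by itself control the joint influence of a whole boundary.

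In this paper we prove \eqref{eq:criterion} on all graphs, asymptotically up to the tree threshold.

\subsection*{Symmetry breaking and main result}
We write $\sigma_A$ for the restriction of $\sigma$ to $A\subseteq V$.

\begin{main}
For every $\varepsilon\in(0,1)$ there are $q_0$ and $c>0$ such that the following holds. Let $q\geq q_0$, $\Delta\leq q^2$ and $w\in[0,1]$ satisfy
\[
w\geq1-(1-\varepsilon)\frac q\Delta .
\]
Let $G$ be a finite graph of maximum degree at most $\Delta$, let $\xi$ be a boundary condition on $\Lambda$ and let $\sigma\sim\PP^\xi_G$. Suppose that $A\subseteq V$ has distance at least $r\geq(\log q)^5$ from $\Lambda$. Then for every transposition $\pi$ of two colors, the laws of $\sigma_A$ and $\pi\circ\sigma_A$ are at total variation distance at most $|A|e^{-cr}$. In particular, for all $v\in A$ and $i\in[q]$,
\[
\Big|\PP^\xi_G[\sigma_v=i]-\frac1q\Big|\leq e^{-cr}.
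\]
\end{main}

The condition $\Delta\leq q^2$ is automatic when $w\leq1-1/q$. So the theorem covers every fixed temperature, including proper colorings with $(1+\varepsilon)\Delta$ colors. The tree shows that $1-\varepsilon$ cannot be replaced by any constant larger than $1$. Conditioning on the outside of a large ball gives the following.

\begin{corollary}
Let $q,\Delta,w$ be as in the Main Theorem. On every infinite graph of maximum degree at most $\Delta$, property \eqref{eq:criterion} holds and every Gibbs measure is invariant under all permutations of the colors.
\end{corollary}

We stress that on a graph with cycles \eqref{eq:criterion} is not known to imply uniqueness. We exclude symmetry breaking, which is the mechanism of the transition on the tree. We do not exclude the coexistence of several symmetric Gibbs measures.

The main ingredient is a new result on the \emph{hard-core model}, in which an independent set $I$ has weight $\lambda^{|I|}$. Weitz \cite{Wei} showed that the regular tree has the smallest critical fugacity among graphs of maximum degree $\Delta$. We show that it also has the smallest critical density.

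\begin{theorem}\label{thm:hardcore}
Let $G$ be an infinite graph of bounded degree and let $\lambda,\delta>0$. Suppose that under some Gibbs measure of the hard-core model with fugacity $\lambda$, the expected number of occupied neighbors of each vertex is at most $1-\delta$. Then this is the only Gibbs measure.
\end{theorem}

This is sharp for every $\Delta\geq3$. Indeed, the homogeneous Markov Gibbs measure on the $\Delta$-regular tree has density exactly $1/\Delta$ at the uniqueness threshold.

Our last result removes $\varepsilon$ and $q_0$ for correlations on bipartite graphs. For $\Lambda=\emptyset$ put $\rho(o,v)=(q\,\PP_G[\sigma_o=\sigma_v]-1)/(q-1)$, and let $\theta=(1-w)/(q-1+w)$. On a tree one has $|\rho(o,v)|=\theta^{\dist(o,v)}$.

\begin{theorem}\label{thm:bipartite}
Let $q,\Delta\geq2$ and let $w\in[0,1]$ satisfy $w>1-q/\Delta$. For every finite bipartite graph of maximum degree at most $\Delta$, every vertex $o$ and every integer $r\geq1$,
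\[
\sum_{v:\ \dist(o,v)\geq r}|\rho(o,v)|\leq\sum_{j\geq r}\Delta(\Delta-1)^{j-1}\theta^j .
\]
\end{theorem}

The right-hand side is the value for the $\Delta$-regular tree, and it is finite precisely when $w>1-q/\Delta$.

\medskip
\noindent{\bf Organization.}
Section~\ref{sec:setup} states our key inequality for hard-core systems and shows how such systems arise inside the Potts model. Section~\ref{sec:main} deduces the Main Theorem. The key inequality and Theorems~\ref{thm:hardcore} and~\ref{thm:bipartite} are proved in Section~\ref{sec:ineq}. Section~\ref{sec:conclude} lists what remains open.

\section{Approach and setup}\label{sec:setup}

After a suitable conditioning, a few color classes of a random coloring form a hard-core system. Its fugacity at $v$ is the inverse of the number of colors available at $v$. Hard-core models hidden in a coloring are also the basis of Yang's work \cite{Yang}. A worst-case bound on these fugacities, combined with Weitz's theorem, leads to the constant $1+1/e$. In graphs with many triangles even the typical fugacities can exceed Weitz's threshold.

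We therefore do not estimate the fugacities. We use instead that all colors see nearly the same fugacities, and that an average color appears less than once in each neighborhood. The other colors thus provide a hard-core system of low density, and we show that this forces decay of correlations for the two colors we wish to compare.

\subsection{A density condition for decay of correlations}

A \emph{hard-core system} consists of a finite graph whose vertices are called \emph{sites}, a family $\cF$ of nonempty \emph{forbidden} sets of sites, and a fugacity $\lambda_x>0$ for each site $x$. A set $I$ is \emph{admissible} if it is independent and contains no forbidden set. The measure $\nu$ gives each admissible $I$ a probability proportional to $\prod_{x\in I}\lambda_x$. We write $\one_x$ for the indicator of $x\in I$ and $N(x)$ for the neighborhood of $x$.

Two sites \emph{interact} if they are adjacent or lie in a common forbidden set. A \emph{pinning} is an event $\Pi=\{I\cap Y=\eta\}$ of positive probability. The sites of $Y$ are \emph{pinned}.

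\begin{definition}[Reference]
A \emph{reference} is a random pair $(J,Z)$ of sets of sites with the following property. Conditionally on $Z$ and $J\cap Z$, the law of $J$ is proportional to $\prod_{x\in J\setminus Z}\lambda_x$ on the independent sets with the given intersection with $Z$. Its \emph{load} at a site $x$ is
\[
\PP[x\in Z]+\EE|J\cap N(x)|+\sum_{f\in\cF:\ x\in f}|f|\max_{z\in f}\PP[z\in J].
\]
\end{definition}

Note that $J$ may contain forbidden sets. The fugacities of sites that always lie in $Z$ play no role. The following is our key inequality.

\begin{theorem}\label{thm:key}
Let $\delta\in(0,1)$ and let $\Pi$ be a pinning of a hard-core system. Suppose that some reference has load at most $1-\delta$ at every unpinned site. Let $(y_z)$ be positive weights with $y_z\leq e^{\delta/2}y_{z'}$ whenever $z$ and $z'$ interact. Then for every unpinned site $x$,
\[
\sum_{z\neq x}y_z\,|\Cov(\one_x,\one_z\mid\Pi)|\leq\frac{y_x}\delta .
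\]
\end{theorem}

We will use it together with two simple lemmas, proved at the end of this section. Write $h(k)=1+\frac12+\dots+\frac1k$.

\begin{lemma}\label{lem:change}
Let $(J,Z)$ be a reference for fugacities $\lambda'$, and suppose that $|\lambda_x/\lambda'_x-1|\leq\gamma$ for all $x$. Then there is a reference $(J,Z')$ for $\lambda$ with $\PP[x\in Z']\leq\PP[x\in Z]+\gamma$ for all $x$.
\end{lemma}

\begin{lemma}\label{lem:shell}
Let $\Pi$ be a pinning, $S$ a set of unpinned sites and $x\notin S$. Suppose that $\sum_{z\in S}|\Cov(\one_x,\one_z\mid\Pi')|\leq\beta$ for all pinnings $\Pi'$ extending $\Pi$. Then
\[
\big|\nu[x\in I\mid\Pi]-\nu[x\in I\mid\Pi,\ I\cap S=\emptyset]\big|\leq\big(1+\max_{z\in S}\lambda_z\big)\,h(|S|)\,\beta .
\]
\end{lemma}

\subsection{Hiding colors}\label{sec:hiding}

We first pass to proper colorings in the standard way. Delete the edges inside $\Lambda$. Given $\sigma\sim\PP_G^\xi$, form a spanning subgraph $H$ of $G$ by keeping each bichromatic edge independently with probability $1-w$. The pair $(\sigma,H)$ has probability proportional to
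\[
(1-w)^{|E(H)|}\,w^{|E\setminus E(H)|}\,\one[\sigma\text{ is proper on }H].
\]
Hence, given $H$, the configuration $\sigma$ is a uniform proper coloring of $H$ extending $\xi$.

Now fix $H$, a linear order on $V$, a set of colors $\cB$, and a set $W\subseteq V\setminus\Lambda$ whose vertices have degree less than $q-|\cB|$ in $H$. Give each $v\in W$ an infinite sequence $\omega_v$ of independent uniform colors from $[q]\setminus\cB$. To \emph{hide $\cB$ on $W$} we do the following.
\begin{enumerate}
\item Erase the color of every vertex $v\in V$ with $\sigma_v\in\cB$.
\item Go through the erased vertices of $W$ in order. Give each such $v$ the first color of $\omega_v$ that is not currently present on $N_H(v)$, and let $Q_v$ be the rejected initial segment of $\omega_v$. Call the resulting partial proper coloring $\tau$.
\item For every other $v\in W$, let $Q_v$ be the longest initial segment of $\omega_v$ consisting of colors in $\tau(N_H(v))$.
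\end{enumerate}
For $v\in W$ let $n_v\geq1$ be the number of colors outside $\cB\cup\tau(N_H(v))$. An \emph{obstacle} with \emph{center} $v\in W$ is a set
\[
\{v\}\cup\{u\in N_H(v):\tau_u=i\},
\]
where $i$ occurs in $Q_v$ and $v$ is the first vertex of the set in the linear order. Every color of $Q_v$ lies in $\tau(N_H(v))$, so every obstacle contains an edge of $H$. The numbers $n_v$ and the obstacles are determined by $(H,\tau,Q)$.

\begin{lemma}\label{lem:hiding}
Conditionally on $(H,\tau,Q)$, the law of $\sigma$ is proportional to
\[
\prod_{v\in W:\ \sigma_v\in\cB}\frac1{n_v}
\]
on the proper colorings of $H$ extending $\xi$ that satisfy the following conditions.
\begin{enumerate}[\rm(i)]
\item If $v\in W$, then $\sigma_v\in\cB\cup\{\tau_v\}$.
\item If $v\notin W$, then $\sigma_v=\tau_v$ when $\tau_v$ is defined, and $\sigma_v\in\cB$ otherwise.
\item No obstacle is contained in $\sigma^{-1}(\cB)$.
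\end{enumerate}
\end{lemma}

\subsection{Proofs of Lemmas~\ref{lem:change}, \ref{lem:shell} and~\ref{lem:hiding}}

\begin{proof}[Proof of Lemma~\ref{lem:change}]
Given $(J,Z)$, decide independently for each $x\notin Z$ whether to add it to $Z$. Leave it out with probability $\min(1,\lambda_x/\lambda'_x)$ if $x\in J$, and with probability $\min(1,\lambda'_x/\lambda_x)$ if $x\notin J$. Both probabilities are at least $1-\gamma$. A site outside the resulting set $Z'$ contributes a factor $\min(\lambda_x,\lambda'_x)$ to the joint law if it lies in $J$, and $\min(1,\lambda'_x/\lambda_x)$ if not. The ratio of these factors is $\lambda_x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shell}]
Pin the sites of $S$ to be empty one at a time, in a uniformly random order. If the current pinning is $\Pi'$, then pinning $z$ changes the probability of $x\in I$ by
\[
\frac{|\Cov(\one_x,\one_z\mid\Pi')|}{\nu[z\notin I\mid\Pi']}\leq(1+\lambda_z)\,|\Cov(\one_x,\one_z\mid\Pi')|.
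\]
When $k$ sites remain, the average of this over $z$ is at most $(1+\max_{z\in S}\lambda_z)\beta/k$. Now sum over $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hiding}]
Fix a possible outcome $(\tau,Q)$. We compute the probability that a given proper coloring $\sigma$ produces it. Conditions (i) and (ii) are clearly necessary, so assume them.

Suppose that the procedure has agreed with $\tau$ until it reaches an erased vertex $v\in W$. Then $\tau_v$ is not present on $N_H(v)$, because $\tau$ is proper. A color $i$ is present if and only if some neighbor $u$ with $\tau_u=i$ was not erased or precedes $v$. So (iii) says exactly that for every erased $v\in W$ all colors of $Q_v$ are rejected.

Put $s=q-|\cB|$. If (iii) holds, an erased $v\in W$ produces $(Q_v,\tau_v)$ with probability $s^{-|Q_v|-1}$. Any other $v\in W$ produces $Q_v$ with probability $n_vs^{-|Q_v|-1}$. The lemma follows from Bayes' rule.
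\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Fix $\varepsilon$, and assume that $\pi$ exchanges the colors $1$ and $2$ and that $r$ is an integer. In this section $c$ and $C$ denote positive constants depending only on $\varepsilon$, and $q$ is sufficiently large. Put
\[
m=\lceil q^{1/10}\rceil,\qquad R=\lceil(\log q)^2\rceil,\qquad L=R^2 .
\]
Distances and balls $B(v,s)$ are taken in $G$. Since $\Delta\leq q^2$, we have $4|B(v,s)|\leq q^{3s}$ for $s\geq1$. In particular, a union bound over all colors and over a ball of radius $L+3$ does not affect a probability of the form $e^{-cm}$, except for the value of $c$.

\subsection{Good and bad vertices}

Call a vertex \emph{light} if it lies outside $\Lambda$ and has degree at most $(1-\varepsilon/2)q$ in $H$. Let $a_u$ be the number of colors missing from $\sigma(N_H(u))$.

Suppose that we hide at most $m^3$ colors on a set $W$ of light vertices. Then $n_u\geq\varepsilon q/3$ for all $u\in W$. We call $u$ \emph{tame} if $u$ and its neighbors in $H$ lie in $W$ and the following hold.
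\begin{enumerate}[(T1)]
\item In $\sigma$, each color appears at most $m$ times on $N_H(u)$.
\item $|Q_u|<m$.
\item Each color is among the first $m$ entries of $\omega_v$ for at most $m^2$ vertices $v\in N_H(u)$.
\end{enumerate}

\begin{lemma}\label{lem:tame}
Suppose that $u$ and its neighbors in $H$ lie in $W$. Given $H$ and the colors outside $W$, each of {\rm(T1)--(T3)} fails with probability at most $e^{-cm}$. If all vertices of $B(u,2)$ are tame, then
\begin{equation}\label{eq:tame}
|n_u-a_u|\leq2m^4\qquad\text{and}\qquad\sum_{\text{obstacles }f\ni u}|f|\leq4m^4 .
\end{equation}
\end{lemma}

\begin{proof}
Given all other colors, a light vertex takes any fixed color with probability at most $2/(\varepsilon q)$. So (T1) fails with probability at most $q(2/\varepsilon)^m/m!$. Given the past of the procedure, each entry of $\omega_u$ is rejected with probability at most $1-\varepsilon/3$, which handles (T2). For a fixed color, the count in (T3) is binomial with mean at most $2m$.

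By (T1) at most $m^4$ neighbors of $u$ are erased, so $|n_u-a_u|\leq m^3+m^4$. The three conditions show that in $\tau$ each color appears at most $m+m^2$ times around any vertex of $B(u,1)$. Hence the obstacles containing $u$ have size at most $2m^2$. By (T2) and (T3), $u$ is the center of at most $m$ obstacles and lies in at most $m^2$ others.
\end{proof}

Let $v$ be a vertex such that $B(v,L+3)$ consists of light vertices. We call $v$ \emph{supported} if there are fugacities $\lambda'$ and a reference $(J,Z)$ for them on the graph $H[B(v,L+2)]$ with the following properties. The set $Z$ always contains the vertices outside $B(v,L)$, every vertex lies in $J$ with probability at most $3/(\varepsilon q)$, and for all $u\in B(v,L)$,
\begin{equation}\label{eq:supported}
|1/\lambda'_u-a_u|\leq2m^4,\qquad\PP[u\in Z]+\EE|J\cap N_H(u)|\leq1-\varepsilon/4 .
\end{equation}
Whether $v$ is supported depends only on $H$ and on the restriction of $\sigma$ to $B(v,L+1)$.

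\begin{lemma}\label{lem:supported}
Suppose that $B(v,L+3)$ consists of light vertices. Given $H$ and the colors outside this ball, $v$ is supported with probability at least $1-e^{-cm}$.
\end{lemma}

\begin{proof}
Choose a uniformly random set $\cB$ of $m^3$ colors, independently of $\sigma$, and hide it on $W=B(v,L+3)$. Let $Y_u$ be the number of neighbors of $u$ in $H$ whose color lies in $\cB$, divided by $m^3$. For fixed $\sigma$, the mean of $Y_u$ is $\deg_H(u)/q\leq1-\varepsilon/2$. If $\sigma$ satisfies (T1) at $u$, then $Y_u$ is the average of a sample of size $m^3$, drawn without replacement from numbers in $[0,m]$. Hoeffding's inequality \cite{Hoe} then gives $\PP[Y_u>1-3\varepsilon/8\mid\sigma]\leq e^{-\varepsilon^2m/32}$.

Let $\mathcal G$ be the event that all $u\in B(v,L+2)$ are tame and satisfy $Y_u\leq1-3\varepsilon/8$. It fails with probability at most $e^{-cm}$. By Markov's inequality, with probability at least $1-e^{-cm}$ both $\mathcal G$ occurs and
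\[
\PP[\mathcal G\text{ fails}\mid\cB,\tau,Q]\leq1/q .
\]
We show that $v$ is supported in this case.

Let $\sigma'$ be a fresh sample from the conditional law of $\sigma$ given $(\cB,\tau,Q)$, and let $b$ be a uniform element of $\cB$. Let $J$ be the set of vertices of $B(v,L+2)$ that have color $b$ in $\sigma'$. Let $Z$ consist of the vertices outside $B(v,L)$, the vertices whose color in $\sigma'$ lies in $\cB\setminus\{b\}$, and the vertices sharing an obstacle with one of the latter. Put $\lambda'_u=1/n_u$.

Condition on $b$, on the other color classes from $\cB$, which determine $Z$, and on the part of the class of $b$ that lies in $Z$. An obstacle with a vertex outside $Z$ has no vertex with a color in $\cB\setminus\{b\}$. It also contains an edge, so it cannot be colored entirely with $b$. It therefore imposes no constraint. By Lemma~\ref{lem:hiding}, $(J,Z)$ is a reference for $\lambda'$.

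Recoloring $u\in W$ from a color in $\cB$ to $\tau_u$ preserves the conditions of Lemma~\ref{lem:hiding}. So $u$ has any given color of $\cB$ with probability at most $1/n_u\leq3/(\varepsilon q)$. For $u\in B(v,L)$, \eqref{eq:tame} now gives the first part of \eqref{eq:supported} and the bound $\PP[u\in Z]\leq Cm^7/q$. Finally, since always $Y_u\leq q/m^3$,
\[
\EE|J\cap N_H(u)|=\EE[Y_u\mid\cB,\tau,Q]\leq1-3\varepsilon/8+m^{-3}.
\]
This proves the second part of \eqref{eq:supported}.
\end{proof}

From now on $(\tau,Q)$ denotes the result of hiding $\{1,2\}$ on the set $W$ of \emph{all} light vertices. A vertex $v$ with $\dist(v,\Lambda)>L+3$ is \emph{good} if all vertices of $B(v,L+3)$ are light, all vertices of $B(v,L+2)$ are tame, and $v$ is supported. Otherwise it is \emph{bad}.

\begin{lemma}\label{lem:sparse}
Any $k$ vertices at mutual distance at least $3L-1$ are all bad with probability at most $e^{-cmk}$.
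\end{lemma}

\begin{proof}
Classify a bad vertex by the first requirement that fails, in the order: light, (T1), (T2), (T3), supported. It suffices to show that $j$ given vertices among our $k$ are all bad of one given type with probability at most $e^{-cmj}$. The probability in the lemma is then at most $5\cdot2^ke^{-cmk/5}$.

The balls of radius $L+3$ around these vertices are disjoint, and no edge joins two of them. Given $\sigma$, the edges of $H$ are independent, and each degree has mean at most $(1-w)\Delta\leq(1-\varepsilon)q$. So the Chernoff bound handles the first type.

For the second and fifth types, condition on $H$. The bounds in Lemmas~\ref{lem:tame} and~\ref{lem:supported}, applied to one ball, hold conditionally on the colors in all the other balls, so they multiply.

For the third and fourth types, condition on $(H,\sigma)$ and choose an offending vertex in each ball. The bound for (T2) holds conditionally on the past of the procedure. The events (T3) in different balls depend on different sequences $\omega_v$. So these bounds multiply as well.
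\end{proof}

\subsection{The system formed by two colors}

Fix an outcome of $(\sigma,H,\tau,Q)$, and hence the sets of good and bad vertices. We define a hard-core system depending only on $(H,\tau,Q)$ and on a large parameter $M$.

Its sites are the pairs $(v,i)$, where $i\in\{1,2\}$ and either $v\in W$ or $\tau_v$ is undefined. We say that $(v,i)$ lies \emph{over} $v$, and we measure distances between sites in $G$. The sites $(u,i)$ and $(v,i)$ are adjacent when $uv\in E(H)$. The forbidden sets are the pairs $\{(v,1),(v,2)\}$ and, for each obstacle $f\subseteq W$ with center $v$ and each $i\in\{1,2\}$, the set
\[
\{(v,i)\}\cup\{(u,3-i):u\in f\setminus\{v\}\}.
\]
Interacting sites are thus at distance at most $2$. The fugacity of $(v,i)$ is $1/n_v$ if $v\in W$, and $M$ otherwise.

Let $\nu_0$ be the measure of this system with the sites over $\Lambda$ pinned according to $\xi$. Let $\nu_1$ be defined in the same way from $\pi\circ\xi$. As $M\to\infty$, every vertex on which $\tau$ is undefined carries an occupied site with probability tending to one. By Lemma~\ref{lem:hiding}, $\nu_0$ then converges to the conditional law of $\{(v,\sigma_v):\sigma_v\in\{1,2\}\}$ given $(H,\tau,Q)$. The system is symmetric in the two colors, so $\nu_1$ converges to the corresponding law for $\pi\circ\sigma$. All estimates below are uniform in $M$.

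Let $\mathbf s\in\{0,1\}$ be uniform, and given $\mathbf s$ let $I\sim\nu_{\mathbf s}$. In this subsection probabilities refer to the pair $(\mathbf s,I)$, and pinnings involve only sites not over $\Lambda$. For a pinning $\Pi$ and an unpinned site $x$ put
\[
\Inf(\Pi,x)=\big|\EE[\mathbf s\mid\Pi,\ x\in I]-\EE[\mathbf s\mid\Pi,\ x\notin I]\big|\leq1,
\]
with $\Inf(\Pi,x)=0$ if $\Pi$ excludes $x\in I$. The next two lemmas bound this quantity by the same quantity at another site. Put $\delta=\varepsilon/5$ and $\kappa=\delta/8$. The first proof reveals a sphere in random order, a device used in \cite{CLMM,CFGZZ}.

\begin{lemma}\label{lem:goodstep}
Let $x$ be an unpinned site over a good vertex $v$. Then
\[
\Inf(\Pi,x)\leq e^{-\kappa R}\max\Inf(\Pi',z),
\]
where the maximum is over pinnings $\Pi'$ extending $\Pi$ and unpinned sites $z$ with $\dist(v,z)\leq R$.
\end{lemma}

\begin{proof}
Take two independent copies of the reference that supports $v$, one for each of the two colors. Put all sites outside $B(v,L+2)$ in $Z$ and not in $J$. By \eqref{eq:tame} and \eqref{eq:supported}, on $B(v,L)$ the fugacities $\lambda'_u$ and $1/n_u$ agree up to a factor $1+O(m^4/q)$. The forbidden sets contribute $O(m^4/q)$ to the load. So Lemma~\ref{lem:change} gives a reference for our system with load at most $1-\delta$ at all sites over $B(v,L)$.

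Let $\Pi'$ extend $\Pi$ and leave $x$ unpinned. Let $\mathcal O$ specify $\mathbf s$ and the states of all sites not over $B(v,L)$. Apply Theorem~\ref{thm:key} with $y_z=\exp(2\kappa\min\{\dist(v,z),L\})$. For $2\leq t\leq L$ it gives
\begin{equation}\label{eq:conditional}
\sum_{z:\ \dist(v,z)\geq t-1}|\Cov(\one_x,\one_z\mid\Pi',\mathcal O)|\leq Ce^{-2\kappa t}.
\end{equation}
Once the unpinned sites at distance $L-1$ and $L$ from $v$ are pinned to be empty, the law of $\one_x$ no longer depends on $\mathcal O$. By Lemma~\ref{lem:shell} and \eqref{eq:conditional} with $t=L$, the probability $\PP[x\in I\mid\Pi',\mathcal O]$ therefore varies with $\mathcal O$ by at most $CL(\log q)e^{-2\kappa L}$.

Let $S$ be the set of sites at distance $R-1$ or $R$ from $v$ that are not pinned by $\Pi$. The law of total covariance and \eqref{eq:conditional} with $t=R$ give
\begin{equation}\label{eq:unconditional}
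\sum_{z\in S}|\Cov(\one_x,\one_z\mid\Pi')|\leq Ce^{-2\kappa R}+q^{3R}\,CL(\log q)e^{-2\kappa L}\leq Ce^{-2\kappa R}.
\end{equation}

Reveal the sites $z_1,z_2,\dots$ of $S$ in a uniformly random order, and let $\Pi_j$ be the pinning just before $z_j$ is revealed. Given $\Pi$ and $I\cap S$, the variables $\one_x$ and $\mathbf s$ are independent. Summing the covariances of the martingale increments, we obtain
\[
|\Cov(\one_x,\mathbf s\mid\Pi)|\leq\sum_j\EE\big[\,|\Cov(\one_x,\one_{z_j}\mid\Pi_j)|\,\Inf(\Pi_j,z_j)\big].
\]
Since $z_j$ is uniform among the remaining sites, \eqref{eq:unconditional} bounds the right-hand side by $Ch(|S|)e^{-2\kappa R}\max\Inf(\Pi',z)$.

The left-hand side equals $\Var(\one_x\mid\Pi)\Inf(\Pi,x)$, and we may assume that $\Pi$ allows $x\in I$. At most $2q$ sites interact with $x$, each of fugacity at most $3/(\varepsilon q)$. So with probability at least $c$ all the unpinned ones are empty, and then $x\in I$ with probability $1/(n_v+1)$. As also $\PP[x\in I\mid\Pi]\leq1/2$, we get $\Var(\one_x\mid\Pi)\geq c/q$. The lemma follows because $Cq\,h(|S|)\leq e^{\kappa R}$.
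\end{proof}

At bad vertices we use a crude estimate. Let $T$ be a set of unpinned sites. Subsets of admissible sets are admissible. So any two possible values of $I\cap T$ are joined, through the empty set, by at most $2|T|$ changes of a single site. Hence
\begin{equation}\label{eq:crude}
\max_{\eta,\eta'}\big|\EE[\mathbf s\mid\Pi,\ I\cap T=\eta]-\EE[\mathbf s\mid\Pi,\ I\cap T=\eta']\big|\leq2|T|\max\Inf(\Pi',z),
\end{equation}
where $z\in T$ and $\Pi'$ extends $\Pi$ by pinning $T\setminus\{z\}$.

\begin{lemma}\label{lem:badstep}
Let $x$ be an unpinned site over a vertex $v$ with $\dist(v,\Lambda)>3L$. Then
\[
\Inf(\Pi,x)\leq q^{9L}\max\Inf(\Pi',z),
\]
where the maximum is over pinnings $\Pi'$ that extend $\Pi$ and pin all sites over $B(v,3L-2)$, and over unpinned sites $z$ with $\dist(v,z)\leq3L$. An empty maximum is zero.
\end{lemma}

\begin{proof}
Apply \eqref{eq:crude} to the set $T$ of unpinned sites over $B(v,3L)$. Its left-hand side is at least $\Inf(\Pi,x)$. If $z$ lies over $B(v,3L-2)$, then $\Pi'$ pins all other sites interacting with $z$. In that case $\one_z$ is conditionally independent of $\mathbf s$, and $\Inf(\Pi',z)=0$.
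\end{proof}

\subsection{Proof of the Main Theorem}

Let $k=\lceil r/\sqrt m\,\rceil$. Call $o\in A$ \emph{exceptional} if some walk in $G$ of length at most $r$ starting at $o$ visits $k$ bad vertices at mutual distance at least $3L-1$. By Lemma~\ref{lem:sparse}, this has probability at most
\[
q^{3r}\,2^{r+1}e^{-cmk}\leq e^{-r}.
\]

Fix an outcome in which no vertex of $A$ is exceptional. We claim that for every pinning $\Pi$ and every unpinned site $x$ over $A$,
\begin{equation}\label{eq:decay}
\Inf(\Pi,x)\leq e^{-\kappa r/2}.
\end{equation}
We may assume that $\Inf(\Pi,x)>0$. Starting from $(\Pi,x)$, repeatedly move to a maximizing pair $(\Pi',z)$. Use Lemma~\ref{lem:goodstep} if the current vertex is good, and assign this step length $R$. Use Lemma~\ref{lem:badstep} if it is bad, and assign this step length $3L$. Stop as soon as the total length is at least $r-3L$. Before that moment the current vertex has distance more than $3L$ from $\Lambda$, so the lemmas apply.

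The visited vertices lie on a walk of length at most $r$. After a step at a bad vertex $v$, all sites over $B(v,3L-2)$ remain pinned, so all later vertices have distance at least $3L-1$ from $v$. The number $b$ of bad steps is therefore less than $k$, and so $b<r/\sqrt m$. Bounding the last influence by $1$, we find
\[
\Inf(\Pi,x)\leq q^{9Lb}\,e^{-\kappa(r-3L-3Lb)}.
\]
Since $L\log q=o(\sqrt m)$ and $L=o(r)$ as $q\to\infty$, this proves \eqref{eq:decay}.

Let $T$ be the set of sites over $A$. The total variation distance between the laws of $I\cap T$ under $\nu_0$ and $\nu_1$ equals $2\,\EE\big|\EE[\mathbf s\mid I\cap T]-\frac12\big|$. By \eqref{eq:crude} and \eqref{eq:decay} it is at most $8|A|e^{-\kappa r/2}$. Letting $M\to\infty$, we get the same bound for the conditional laws of $\sigma_A$ and $\pi\circ\sigma_A$ given $(H,\tau,Q)$. Averaging over $(H,\tau,Q)$ shows that the unconditional laws are at distance at most
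\[
|A|e^{-r}+8|A|e^{-\kappa r/2}\leq|A|e^{-\kappa r/3}.
\]
For $A=\{v\}$ this says that the probabilities of any two colors differ by at most $e^{-\kappa r/3}$, which gives the last assertion.\qed

\section{Proof of the inequalities}\label{sec:ineq}

We begin with Theorem~\ref{thm:bipartite}, whose proof shows where the sharp constant comes from: a connected graph has at least as many edges as vertices, minus one. That argument needs a consistent orientation of all two-colored clusters, which the bipartition provides. For Theorem~\ref{thm:key} we replace the orientation by the degree of a polynomial over $\FF_2$.

\subsection{Bipartite graphs}

\begin{proof}[Proof of Theorem~\ref{thm:bipartite}]
Put $t=1-w$ and let $(\sigma,H)$ be as in Section~\ref{sec:hiding}. Consider the subgraph of $H$ induced by the vertices of colors $1$ and $2$. Let $K$ be its component containing $o$, with $K=\emptyset$ if $\sigma_o\notin\{1,2\}$. Exchanging the two colors on a component preserves the weight of $(\sigma,H)$; this is the cluster move of \cite{WSK}, see also \cite{FS}.

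Let $s_v=\one[\sigma_v=1]-\one[\sigma_v=2]$, and for an edge $uv$ let
\[
s_{uv}=\one[(\sigma_u,\sigma_v)=(1,2)]-\one[(\sigma_u,\sigma_v)=(2,1)].
\]
Let $\chi_v=1$ on the side of the bipartition containing $o$, and $\chi_v=-1$ on the other side. We have $s_os_v=\chi_v$ for $v\in K$, and the contributions of other components cancel. Therefore
\[
\EE[s_os_v]=\chi_v\PP[v\in K],\qquad t\,\EE[s_os_{uv}]=\chi_u\PP[uv\in E(K)].
\]
Put $D=\PP[\sigma_o=\sigma_u]-\PP[\sigma_o=\sigma_v]$. By the symmetry of the colors,
\[
\EE[s_os_v]=\frac2q\rho(o,v),\qquad\EE[s_os_{uv}]=\frac{2D}{q(q-1)}=\frac1q\,\EE[s_o(s_u-s_v)].
\]
It follows that $\PP[v\in K]=\frac2q|\rho(o,v)|$ and
\begin{equation}\label{eq:edge}
\PP[uv\in E(K)]=\frac tq\big(\PP[u\in K]+\PP[v\in K]\big).
\end{equation}

Write $S_r$ for the left-hand side in the theorem. A spanning tree of $K$ rooted at $o$ assigns distinct incident edges to the vertices of $K\setminus\{o\}$. So $K$ has at least as many edges with an endpoint at distance at least $r$ from $o$ as it has vertices at such a distance. Take expectations and use \eqref{eq:edge}. This gives $qS_1\leq t\Delta(S_1+1)$. For $r\geq2$, a vertex at distance $r-1$ has at most $\Delta-1$ neighbors at distance $r$, and we get
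\[
qS_r\leq t\Delta S_r+t(\Delta-1)(S_{r-1}-S_r).
\]
Since $\theta=t/(q-t)$ and $t\Delta<q$, these inequalities read $S_1\leq\Delta\theta/(1-(\Delta-1)\theta)$ and $S_r\leq(\Delta-1)\theta S_{r-1}$.
\end{proof}

\subsection{A degree function on boxes}

Let $X$ be a finite set with positive weights $(y_u)$. We identify subsets of $X$ with vectors in $\FF_2^X$ and write $e_u$ for the unit vectors. We use the metric $d(a,b)=\sum_{u:\,a_u\neq b_u}y_u$.

Fix a $1$-Lipschitz function $F:\FF_2^X\to\mathbb R$. Order $\FF_2^X$ by the value of $F$, breaking ties lexicographically, and denote this total order by $\prec$. Suppose that $F(a+e_u)=F(a)+y_u$ and that $b_u=a_u$. Then
\begin{equation}\label{eq:order}
b\prec a\quad\Longrightarrow\quad b+e_u\prec a+e_u .
\end{equation}
Indeed, $F(b+e_u)\leq F(b)+y_u\leq F(a+e_u)$. Equality forces $F(b)=F(a)$, and then the two ties are broken in the same way.

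A \emph{box} $\cA$ is an affine subspace of $\FF_2^X$ whose directions are spanned by disjoint nonempty sets, its \emph{blocks}. The weight of a block is the least weight of its elements, and $\|\cA\|$ is the sum of the weights of the blocks. A base point gives coordinates $\zeta_1,\zeta_2,\ldots$ on $\cA$, one for each block. Every function $\cA\to\FF_2$ is then a unique multilinear polynomial. Its \emph{degree} is the largest weight of a monomial, where each variable has the weight of its block. The degree does not depend on the base point and is subadditive under products.

For $a\in\cA$, a \emph{separator} of $a$ is a function $p:\cA\to\FF_2$ with $p(a)=1$ and $p(b)=0$ for all $b\prec a$ in $\cA$. Let $\deg(a,\cA)$ be the least degree of a separator, and put
\[
\psi(a,\cA)=2\deg(a,\cA)-\|\cA\| .
\]
This notion of degree and the next lemma come from the theory of standard monomials of finite point sets, cf.\ \cite{ARS}.

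\begin{lemma}\label{lem:meanzero}
For every box, $\sum_{a\in\cA}\psi(a,\cA)=0$.
\end{lemma}

\begin{proof}
Let $P_t$ be the vector space of functions of degree at most $t$. We have $\deg(a,\cA)\leq t$ if and only if $a$ is the first point of the support of some $p\in P_t$. By Gaussian elimination there are exactly $\dim P_t$ such points. So the numbers $\deg(a,\cA)$ form the same multiset as the degrees of the multilinear monomials, whose average is $\|\cA\|/2$.
\end{proof}

\begin{lemma}\label{lem:comparison}
Let $\cA\ni a$ be a box, let $u$ lie in none of its blocks, and put $a'=a+e_u$. Let $\cA'\ni a'$ be a box whose blocks arise from those of $\cA$ in one of two ways:
\begin{enumerate}[\rm(a)]
\item some $k\geq0$ blocks are replaced by a single block, their union together with $u$;
\item some $k\geq0$ blocks are discarded.
\end{enumerate}
If $F(a')-F(a)=\varsigma y_u$ with $\varsigma\in\{1,-1\}$, then
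\[
\varsigma\big(\psi(a',\cA')-\psi(a,\cA)\big)\geq\|\cA'\|-\|\cA\| .
\]
\end{lemma}

\begin{proof}
Take $a$ and $a'$ as base points. Let $\zeta_1,\dots,\zeta_k$ be the coordinates of the affected blocks, with weights $t_1\leq\dots\leq t_k$. In case (a) let $\zeta_0$ be the coordinate of the new block. Its weight is $t_0=\min\{y_u,t_1,\dots,t_k\}$.

Let $\phi:\cA'\to\cA$ reset the entry at $u$ to $a_u$. In coordinates, $\phi$ sets $\zeta_1,\dots,\zeta_k$ equal to $\zeta_0$ in case (a) and to $0$ in case (b), and it preserves the other coordinates. Note that $\phi(a')=a$, and that every $b'\in\cA'$ equals $\phi(b')$ or $\phi(b')+e_u$.

Suppose that $\varsigma=-1$. Then $b'\prec a'$ implies $\phi(b')\prec a$. This follows from $a'\prec a$ if $b'=\phi(b')$, and from \eqref{eq:order} applied to $a'$ otherwise. So if $p$ is a separator of $a$, then $p\circ\phi$ is a separator of $a'$, and its degree is no larger. Hence $\deg(a',\cA')\leq\deg(a,\cA)$, which is the claim.

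Now suppose that $\varsigma=1$, and let $p$ be a separator of $a'$ of least degree. If $b\in\cA$ and $b\prec a$, then both $b$ and $b+e_u$ precede $a'$, by \eqref{eq:order}.

Consider first case (a) with $k=0$. Write $p=p_0+\zeta_0p_1$, where $p_0$ and $p_1$ do not involve $\zeta_0$. Then $p_1(b)=p(b)+p(b+e_u)$ vanishes for $b\prec a$, and $p_1(a)=1$ because $a\prec a'$. So $\deg(a',\cA')\geq\deg(a,\cA)+y_u$. As $\|\cA'\|=\|\cA\|+y_u$, the claim follows.

In the remaining cases $\phi$ is injective. Let $\tilde p:\cA\to\FF_2$ equal $p\circ\phi^{-1}$ on the image of $\phi$ and zero elsewhere. It is a separator of $a$. In case (a) it is obtained from $p$ by substituting $\zeta_1$ for $\zeta_0$ and multiplying by $\prod_{i=2}^k(1+\zeta_1+\zeta_i)$. This raises the degree by at most $(t_1-t_0)+t_2+\dots+t_k$. In case (b) it is obtained by multiplying by $\prod_{i=1}^k(1+\zeta_i)$, which raises the degree by at most $t_1+\dots+t_k$. In both cases
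\[
\deg(a,\cA)\leq\deg(a',\cA')+\|\cA\|-\|\cA'\|,
\]
and this is the claim.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:key} and Theorem~\ref{thm:hardcore}}

We exchange clusters between two independent configurations, as in the disagreement percolation of van den Berg and Steif \cite{BS}. However, we never estimate the size of a cluster.

\begin{proof}[Proof of Theorem~\ref{thm:key}]
We may assume that $\Pi$ allows $x\in I$. Let $\nu^0$ and $\nu^1$ be the measures conditioned on $\Pi$ and on $x\notin I$ and $x\in I$ respectively. By Kantorovich duality for the metric $d$, there are a coupling $(I^0,I^1)$ of $\nu^0$ and $\nu^1$ and a $1$-Lipschitz function $F$ on all sets of sites such that almost surely
\begin{equation}\label{eq:tight}
F(I^1)-F(I^0)=d(I^0,I^1).
\end{equation}
We define $\psi$ using this $F$. Let $(J,Z)$ be the reference, independent of the coupling.

For an admissible set $I$, a \emph{cluster} is a component of the subgraph induced by the symmetric difference $I\triangle J$. A cluster is \emph{frozen} if it contains $x$, a pinned site or a site of $Z$, or if it meets a forbidden set contained in $I\cup J$. Let $\cA(I)$ be the box through $I$ whose blocks are the clusters that are not frozen, and put $\Psi(I)=\psi(I,\cA(I))$.

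Exchanging $I$ and $J$ on a block keeps both sets independent. It preserves $I\cup J$, $I\cap J$, $J\cap Z$, the pinning and the product of the weights of $I$ and $J$. It also keeps $I$ admissible, because it does not touch any forbidden set contained in $I\cup J$. So for $i\in\{0,1\}$, given $Z$, $I^i\cup J$, $I^i\cap J$ and the restriction of $I^i$ to the frozen clusters, the set $I^i$ is uniform on $\cA(I^i)$. By Lemma~\ref{lem:meanzero},
\begin{equation}\label{eq:zero}
\EE\Psi(I^0)=\EE\Psi(I^1)=0 .
\end{equation}

Go from $I^0$ to $I^1$ one site at a time, in a fixed order, first deleting the sites of $I^0\setminus I^1$ and then adding those of $I^1\setminus I^0$. All intermediate sets are admissible. By \eqref{eq:tight}, the step at a site $u$ increases $F$ by exactly $y_u$.

Consider one step, in either direction, between $I$ and $I\cup\{u\}$, where $u\notin I$. Let $a$ be the one of these two sets that agrees with $J$ at $u$, and let $a'$ be the other. Then $a'\triangle J=(a\triangle J)\cup\{u\}$, and the neighbors of $u$ in this set lie in $J$. Any forbidden set contained in $a'\cup J$ but not in $a\cup J$ contains $u$. Hence $\cA(a')$ arises from $\cA(a)$ as in Lemma~\ref{lem:comparison}: case (b) occurs if the cluster of $u$ is frozen, and case (a) otherwise. So the step increases $\Psi$ by at least $D:=\|\cA(a')\|-\|\cA(a)\|$.

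To bound $D$, put
\[
U=|J\cap N(u)|,\qquad U'=\sum_{f\in\cF:\ u\in f\subseteq I\cup J\cup\{u\}}|f| .
\]
Each affected block contains a neighbor of $u$ in $J$, or a site other than $u$ of a set counted in $U'$. In particular it has weight at most $e^{\delta/2}y_u$. We claim that for $u\neq x$,
\begin{equation}\label{eq:euler}
D\geq y_u\big(1-e^{\delta/2}(\one[u\in Z]+U+U')\big).
\end{equation}

In case (a) we have $k\leq U$. If the new block has weight $y_u$, then $D\geq y_u-e^{\delta/2}ky_u$. Otherwise it has the weight of one of the old blocks, and $D\geq-e^{\delta/2}(k-1)y_u$. Both bounds imply \eqref{eq:euler}.

In case (b) the cluster of $u$ is frozen. So $u\in Z$, or $U'>0$, or a neighbor of $u$ lies in a cluster that was already frozen. In each of these situations $k\leq\one[u\in Z]+U+U'-1$, and \eqref{eq:euler} follows from $D\geq-e^{\delta/2}ky_u$.

For $u=x$ we are in case (b), and $D\geq-e^{\delta/2}(U+U')y_x$.

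Since $I\cup\{u\}$ is admissible, every forbidden set has a site outside it, and this site must lie in $J$ for the set to be counted in $U'$. So the expectation of $\one[u\in Z]+U+U'$ over $(J,Z)$ is at most the load at $u$. Moreover $e^{\delta/2}(1-\delta)\leq1-\delta/3$. Summing over the steps and using \eqref{eq:zero}, we obtain
\[
0\geq\frac\delta3\sum_{u\neq x}y_u\,\PP[u\in I^0\triangle I^1]-y_x .
\]
The theorem follows, because $|\Cov(\one_x,\one_u\mid\Pi)|\leq\frac14\PP[u\in I^0\triangle I^1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardcore}]
We may assume that $\delta<1$. Fix a vertex $v$ and a large radius $\ell$, and consider the hard-core system on $B(v,\ell+1)$ with no forbidden sets. Let $Z$ be the sphere of radius $\ell+1$, and let $J$ be the restriction of a sample from the given Gibbs measure. This is a reference with load at most $1-\delta$ on $B(v,\ell)$.

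Theorem~\ref{thm:key}, with $y_z=e^{\delta\dist(v,z)/2}$, applies to every pinning that pins $Z$. Use Lemma~\ref{lem:shell} to empty the sphere of radius $\ell$. It shows that, given any pinning of a fixed finite set, the probability that $v$ is occupied depends on the configuration on $Z$ by at most $O(\ell e^{-\delta\ell/2})$. By the chain rule, the conditional law of any finite set is asymptotically independent of a distant boundary condition. So the Gibbs measure is unique.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

We end with three problems that our results leave open.

\medskip
\paragraph{\bf Uniqueness}
Our proof conditions on $(H,\tau,Q)$, and it uses that exchanging two colors on the boundary does not change the law of this triple. A general change of the boundary condition does change that law. To prove uniqueness one would have to control this effect. For large $q$ this amounts to showing that the densities of a hard-core system determine its fugacities locally. Is the Gibbs measure unique on every graph under the hypotheses of the Main Theorem?

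\medskip
\paragraph{\bf The exact threshold}
Theorems~\ref{thm:hardcore} and~\ref{thm:bipartite} are exact. The factor $1-\varepsilon$ in the Main Theorem pays for the fluctuations of the degrees in $H$ and for the small differences between the fugacities seen by different colors. We expect \eqref{eq:criterion} to hold on every graph whenever $w>1-q/\Delta$ and $w>0$. A first step would be to extend Theorem~\ref{thm:bipartite} to graphs with odd cycles.

\medskip
\paragraph{\bf Zero-free regions}
De Boer, Buys and Regts \cite{BBR} asked whether the partition functions of all graphs of maximum degree $\Delta\geq q$ are nonzero on a common complex neighborhood of $(1-q/\Delta,1]$. A perturbation of $w$ is symmetric in the colors, so it raises the same difficulty as the uniqueness problem above. Our methods do not answer this question.

\end{document}
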